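\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\e}{\mathbb{E}}
\newcommand{\Reals}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{{\cal F}}
\newcommand{\G}{{\cal G}}
\newcommand{\PP}{{\cal P}}
\newcommand{\U}{{\cal U}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hfill$\Box$\par\medskip}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}

\begin{document}

\title{Replica symmetry breaking in a field\\ for long-range spin glasses.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Ising spin glass on $\Z^d$ with Gaussian couplings of size
$|x-y|^{-\alpha d}$ breaks replica symmetry at low temperature in a Gaussian
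external field of any strength, whenever $1/2<\alpha<3/4$. This range extends past
the value $\alpha=2/3$ at which the de Almeida-Thouless line has been predicted to
disappear. The long-range couplings may be arbitrarily weak compared to the
nearest neighbor ones. The proof applies Guerra's interpolation to one length
scale at a time.
\end{abstract}
\vspace{0.5cm}

\section{Introduction.}

The line of de Almeida and Thouless \cite{AT} is the most distinctive prediction
of the mean field theory of spin glasses. Below this line replica symmetry is
broken, although the external field has removed the spin flip symmetry. For the
Sherrington-Kirkpatrick model this was deduced by Toninelli \cite{Ton} from
Guerra's bound \cite{Guerra}. In finite dimensions it is a central point of
disagreement between Parisi's picture \cite{Parisi} and the droplet theory
\cite{FH}, which allows no glassy phase in a field. A standard test case is the
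model of Kotliar, Anderson and Stein \cite{KAS}, where the coupling between sites
$x,y\in\Z$ has size $|x-y|^{-\alpha}$ and the value $\alpha=2/3$ plays the role of
dimension six. Simulations \cite{KY}, \cite{KLY} and renormalization group
arguments \cite{MB} led to the conclusion that the line is absent for
$\alpha>2/3$, while the simulations in \cite{LPRR} led to the opposite one (see
\cite{APPR} for recent work). Rigorous results are available at high temperature
\cite{FZ}, for $\alpha>1$ \cite{COE}, in the Kac limit \cite{FT}, and on
Migdal-Kadanoff lattices in zero field \cite{Pei}. In this paper we prove that
replica symmetry is broken in a field for all $1/2<\alpha<3/4$, in every
dimension. In particular, the glassy phase in a field does not end at
$\alpha=2/3$.

Let $\Lambda=(\Z/L\Z)^d$, let $N=L^d$ and let $|x|$ be the distance from $x$ to
$0$ in the sup norm. On $\Sigma=\{-1,+1\}^\Lambda$ we consider the Hamiltonian
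\begin{equation}
H(\sigma)=\sum_{\{x,y\}}\sqrt{w(x-y)}\,g_{xy}\sigma_x\sigma_y
+h\sum_{x}g_x\sigma_x,
\label{H}
\end{equation}
where the first sum is over pairs of distinct sites and all $g_{xy},g_x$ are
independent standard Gaussian. The number $h>0$ is fixed. The function $w$ is
even, $w(0)=0$, and $w$ may depend on $L$. We only assume that for some constants
$a,b>0$,
\begin{equation}
w(x)\geq a|x|^{-2\alpha d}\,\,\,\mbox{ for }\,\,\,x\neq0
\qquad\mbox{and}\qquad
h^2+\sum_x w(x)\leq b.
\label{hyp}
\end{equation}
This covers the model simulated in \cite{KY}. It also covers the nearest neighbor
Edwards-Anderson model with an arbitrarily weak power law tail added. Let
$\la\cdot\ra$ be the average over independent replicas $\sigma^1,\sigma^2,\ldots$
from the Gibbs measure proportional to $\exp\beta H(\sigma)$, and let
$$
R_{l,l'}=\frac1N\sum_x\sigma^l_x\sigma^{l'}_x,\qquad
q_*=\e\la R_{1,2}\ra,\qquad
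V_L=\e\bigl\la(R_{1,2}-q_*)^2\bigr\ra .
$$
Replica symmetry means that $V_L\to0$. Our main result is the following.

\begin{theorem}\label{Th1}
Let $d\geq1$ and $1/2<\alpha<3/4$. There exist $\beta_0,c_0>0$ depending only on
$d,\alpha,a,b$ such that, under (\ref{hyp}), for all $\beta\geq\beta_0$,
$$
\liminf_{L\to\infty}V_L\geq c_0\,\beta^{-2}.
$$
\end{theorem}

Notice that the constants do not deteriorate as $h\downarrow0$. The
Ghirlanda-Guerra identities \cite{GG} turn this bound into the usual signatures of
replica symmetry breaking.

\begin{theorem}\label{Th2}
For fixed $\beta,h>0$ we have
$$
\e\bigl\la(R_{1,2}-\la R_{1,2}\ra)^2\bigr\ra=\frac23V_L+O(N^{-1/2}),\qquad
\Var\la R_{1,2}\ra=\frac13V_L+O(N^{-1/2})
$$
and, uniformly over nonempty $B\subseteq\Lambda$,
\begin{equation}
\frac1{|B|^2}\sum_{x,y\in B}
\e\bigl(\la\sigma_x\sigma_y\ra-\la\sigma_x\ra\la\sigma_y\ra\bigr)^2
\geq\frac13V_L-O(N^{-1/2}).
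\label{chi}
\end{equation}
\end{theorem}

Thus, at low temperature, the overlap fluctuates under the Gibbs measure, its
distribution is not self-averaging, and the spin glass susceptibility is
proportional to the volume. Since $B$ can be kept fixed as $L\to\infty$, the
truncated correlations also fail to decay in any infinite volume limit. Our proof
does not reach $\alpha\geq3/4$, so it says nothing about purely short-range models,
and it uses that the couplings and the field are centered Gaussian.

{\it Cascade fields.} We will replace the couplings of one length scale by an
external field indexed by a Derrida-Ruelle cascade, leaving all other couplings in
place. Let us call an even function $K:\Lambda\to\Reals$ a kernel if $K(x)\geq0$
for $x\neq0$, and let
$$
H_K(\sigma)=\sum_{\{x,y\}}\sqrt{K(x-y)}\,g_{xy}\sigma_x\sigma_y,\qquad g=(g_{xy}).
$$
Throughout the paper $\rho$ denotes a finitely supported probability measure on
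$[0,\infty)$ and $m(v)=\rho([0,v])$. Take $\bar v$ with $m(\bar v)=1$. For
$y\in\Reals^\Lambda$ let
$$
\Phi(\bar v,y)=\log\sum_\sigma\exp\bigl(H_K(\sigma)+y\cdot\sigma\bigr)-\frac{N\bar v}2
$$
and, recursively, if $m$ is constant on $[v,v')$, let
\begin{equation}
\Phi(v,y)=\frac1{m(v)}\log\e_z\exp m(v)\Phi\bigl(v',y+\sqrt{v'-v}\,z\bigr).
\label{rec}
\end{equation}
Here $z$ is standard Gaussian in $\Reals^\Lambda$, and the right hand side means
$\e_z\Phi$ if $m(v)=0$. Equivalently,
$\partial_v\Phi=-(\Delta\Phi+m|\nabla\Phi|^2)/2$. The choice of $\bar v$ does not
matter. We define
$$
\F(K,\rho)=\frac1N\,\e\,\Phi(0,0)-\frac14\sum_{x\in\Lambda}K(x)
\qquad\mbox{and}\qquad
\F(K,\eta)=\F(K,\delta_\eta).
$$
Up to an explicit constant, $\F(\beta^2w,\beta^2h^2)$ is the free energy of
(\ref{H}).

Given $g$ and an independent Brownian motion $Z$ in $\Reals^\Lambda$, let
$$
dY_v=m(v)\nabla\Phi(v,Y_v)\,dv+dZ_v,\qquad Y_0=0,
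$$
and sample $\sigma$ with probability proportional to
$\exp(H_K(\sigma)+Y_{\bar v}\cdot\sigma)$. Let $\G_v$ be the $\sigma$-algebra
generated by $g$ and $(Y_s)_{s\leq v}$. We write $\e_v$ for the expectation under
which $\sigma^1,\sigma^2,\ldots$ are copies of $\sigma$, conditionally independent
given $\G_v$. At the atoms of $\rho$ these are the measures in the error terms of
\cite{Guerra}. Panchenko and Talagrand \cite{PT} identified them with Gibbs
averages over the cascade, conditioned on the level at which the replicas
separate. For $B\subseteq\Lambda$ let
$$
R_B=\frac1{|B|}\sum_{x\in B}\sigma^1_x\sigma^2_x
\qquad\mbox{and}\qquad
\Gamma(v)=\e_vR_B .
$$
By translation invariance, $\Gamma(v)$ does not depend on $B$.

{\it Guerra's interpolation at one scale.} Let $u_B(x)=|B\cap(B+x)|/|B|^2$, let
$\U_n$ be the convex hull of the kernels $u_B$ with $|B|\geq n$, and let
$$
\omega(T)=T^{-1/2}\log(2+T).
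$$
Until Section \ref{SecScales}, the letter $C$ stands for absolute constants.

\begin{theorem}\label{Th3}
Let $K$ be a kernel, $U\in\U_n$ and $t,\eta>0$. Then for all $\rho$,
\begin{equation}
\F(K+tU,\eta)\leq\PP(\rho):=\F(K,\rho)+\frac1{4t}\int(v-\eta)^2\,d\rho(v).
\label{upper}
\end{equation}
For every $\eps>0$ there exists $\rho$ supported in $[\eta,\eta+t]$ such that
\begin{equation}
\PP(\rho)\leq\F(K+tU,\eta)+Ct\,\omega(nt)
\label{lower}
\end{equation}
and such that the function $\Gamma$ associated with $(K,\rho)$ satisfies
\begin{equation}
\Bigl|\Gamma(v)-\frac{v-\eta}t\Bigr|\leq\eps
\quad\mbox{and}\quad
\Gamma'(v)\leq\frac2t
\quad\mbox{on the support of }\rho.
\label{contact}
\end{equation}
\end{theorem}

Inequality (\ref{upper}) is Guerra's bound, written in the Hopf-Lax form of Mourrat
\cite{Mourrat}. The method behind (\ref{lower}) is due to Aronow and Lopatto
\cite{AL}. They obtained a rate of convergence in the Parisi formula by optimizing
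along the interpolation and estimating the error terms by gauge symmetry and the
Brascamp-Lieb inequality. We adapt their argument to local overlaps and to an
arbitrary kernel $K$, on which the error does not depend.

{\it Why the order parameter is not trivial.} The functional $\F(K,\rho)$ contains
the whole short-range system, so we cannot compute the measure $\rho$ in Theorem
\ref{Th3}. Instead, we will show that the median of $1-\Gamma$ under $\rho$ is much
smaller than its mean. The mean is at least of order $1/\beta$, because the energy
does not vanish at low temperature. The median is controlled by the following.

\begin{theorem}\label{Th4}
Suppose that $\rho$ is supported in $(0,\infty)$ and that $\Gamma'\leq2/t$ on its
support. Let $B$ be a set of $n$ sites such that $K(x-y)\geq\kappa>0$ for all
distinct $x,y\in B$. Then, on a set of $\rho$-measure at least $1/2$,
\begin{equation}
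1-\Gamma(v)\leq C\,\frac{\log(2n+1)}{\kappa n}
+C\Bigl(\frac{\log(2+nt)}{nt}\Bigr)^{1/2}.
\label{gap}
\end{equation}
\end{theorem}

This is a version of the stability arguments of \cite{ES} and \cite{TAP}, by which
long-range couplings leave room for only a few soft spins. For the Coulomb glass,
the link between such a pseudogap and a glassy phase was proposed in \cite{MI}.

It remains to pass from a finite scale to the whole torus. This is the phenomenon
called overlap locking in \cite{FPR}. We will use that the right hand side of
(\ref{upper}) does not depend on $U$ and that, after a recentering, its infimum is
concave in $1/t$. These two facts carry a lower bound on the variance from each
scale to the next with a summable loss.

\section{Properties of the error terms.}\label{SecErr}

In this section we estimate the fluctuations of $R_B$ under $\e_v$ and prove
Theorem \ref{Th3}. We start with some standard consequences of (\ref{rec}); see
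\cite{AC} for one spin and \cite{AL} for $N$ spins.

By H\"older's inequality, $\Phi(v,y)$ is jointly convex in $(g,y)$. At $y=Y_v$, its
derivatives in $y_x$ and $g_{xx'}$ are the conditional expectations, given $\G_v$,
of $\sigma_x$ and $\sqrt{K(x-x')}\sigma_x\sigma_{x'}$. Let $v_1<\ldots<v_k$ be the
atoms of $\rho$, let $\rho_l$ be their weights, and write
$m_l=\rho_1+\ldots+\rho_l$, $m_0=0$ and $X_l=\Phi(v_l,Y_{v_l})$. As a reference
measure we take the Gaussian law under which $Y$ is a Brownian motion independent
of $g$. Then $(g,Y_{v_1},\ldots,Y_{v_l})$ has density
\begin{equation}
\prod_{2\leq i\leq l}\exp m_{i-1}(X_i-X_{i-1})
=\exp\Bigl(m_{l-1}X_l-\sum_{i<l}\rho_iX_i\Bigr),
\label{dens0}
\end{equation}
which is the change of density in \cite{PT}. Therefore,
$(g,Y_{v_1},\ldots,Y_{v_k},\sigma)$ has density
\begin{equation}
\exp\Bigl(H_K(\sigma)+Y_{v_k}\cdot\sigma-\frac{Nv_k}2-\sum_{l\leq k}\rho_lX_l\Bigr).
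\label{dens}
\end{equation}
Gaussian integration by parts gives
\begin{equation}
\e\,g_{xy}\sigma_x\sigma_y
=\sqrt{K(x-y)}\int\bigl(1-\e_v\,\sigma^1_x\sigma^2_x\sigma^1_y\sigma^2_y\bigr)\,d\rho(v).
\label{ibp}
\end{equation}
It follows that, as long as $K+su_B$ is positive on the support of $u_B$ away from
$0$,
\begin{equation}
\frac d{ds}\F(K+su_B,\rho)=-\frac14\int\e_vR_B^2\,d\rho(v).
\label{dK}
\end{equation}

Let $M_v=\nabla\Phi(v,Y_v)=\e(\sigma\,|\,\G_v)$, let $\Theta_v=\nabla^2\Phi(v,Y_v)$
and let $Q_v$ be the covariance matrix of $\sigma$ given $\G_v$. By It\^o's
formula,
$$
dM_v=\Theta_v\,dZ_v
\qquad\mbox{and}\qquad
d\Theta_v=-m(v)\Theta_v^2\,dv+\nabla^3\Phi\,dZ_v .
$$
Since $\Theta_{\bar v}=Q_{\bar v}$, we get
$$
Q_v=\e\Bigl(Q_{\bar v}+\int_v^{\bar v}\Theta_s^2\,ds\,\Big|\,\G_v\Bigr),\qquad
\Theta_v=\e\Bigl(Q_{\bar v}+\int_v^{\bar v}m(s)\Theta_s^2\,ds\,\Big|\,\G_v\Bigr).
$$
Consequently, in the sense of quadratic forms and for every site $x$,
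\begin{equation}
m(v)Q_v\leq\Theta_v\leq Q_v,\qquad
\Gamma(v)=\e M_{v,x}^2,\qquad
\Gamma'(v)=\sum_y\e\,\Theta_{v,xy}^2 .
\label{ito}
\end{equation}
In particular, $\Gamma$ is nondecreasing with values in $[0,1]$, and
$0\leq\nabla^2\Phi\leq N$. Differentiating the equation for $\Phi$ and using
Gronwall's lemma bounds $\nabla^3\Phi$ in terms of $N$ and $\bar v$. Hence
$\Gamma'$ is bounded and Lipschitz, with constants depending only on $N$ and
$\bar v$.

Next, let $\tilde m,\tilde\Phi$ correspond to another measure $\tilde\rho$. It\^o's
formula for $(\tilde\Phi-\Phi)(v,Y_v)$ gives
$$
\F(K,\tilde\rho)-\F(K,\rho)=\frac1{2N}\,\e\int_0^{\bar v}
\bigl((\tilde m-m)|\nabla\tilde\Phi|^2+m|\nabla\tilde\Phi-\nabla\Phi|^2\bigr)(v,Y_v)\,dv .
$$
Again by Gronwall's lemma, $\nabla\tilde\Phi-\nabla\Phi=O(\|\tilde m-m\|_1)$, so
\begin{equation}
\F(K,\tilde\rho)-\F(K,\rho)=\frac12\int(\tilde m-m)\Gamma\,dv+O(\|\tilde m-m\|_1^2).
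\label{dm}
\end{equation}
In particular, $\partial\F/\partial v_l=-\rho_l\Gamma(v_l)/2$.

We will use the Brascamp-Lieb inequality (Theorem 4.1 in \cite{BL}): if a
probability density is proportional to $e^{-W}$ and $\nabla^2W>0$, then
\begin{equation}
\Var f\leq\e\,\nabla f\cdot(\nabla^2W)^{-1}\nabla f
=\e\sup_{\zeta\neq0}\frac{(\partial_\zeta f)^2}{\partial_\zeta^2W}.
\label{BL}
\end{equation}
Fix $B\subseteq\Lambda$ and, following \cite{AL}, consider
$$
A_v=\frac1{|B|}\sum_{x\in B}\Bigl(\sigma_xM_{v,x}-\frac12M_{v,x}^2\Bigr).
$$
A superscript $B$ will denote the $B\times B$ submatrix. By (\ref{ito}),
\begin{equation}
\e\tr(\Theta_v^BQ_v^B)\leq\frac{|B|\,\Gamma'(v)}{m(v)}
\qquad\mbox{and}\qquad
\e\tr\bigl((Q_v^B)^2\bigr)\leq\frac{|B|\,\Gamma'(v)}{m(v)^2}.
\label{traces}
\end{equation}

\begin{lemma}\label{Lem1}
If $v_1>0$ then, for any numbers $f_1,\ldots,f_k$,
$$
\Var\sum_l\rho_lf_lA_{v_l}\leq\frac1{|B|}\sum_l\rho_lf_l^2\,\frac{\Gamma'(v_l)}{m_l}.
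$$
\end{lemma}
\textbf{Proof.}
For $\tau\in\Sigma$, the gauge transformation
$$
(g_{xy},Y_{v,x},\sigma_x)\to(\tau_x\tau_yg_{xy},\tau_xY_{v,x},\tau_x\sigma_x)
$$
preserves the joint law and does not change $A_v$. The conditional law of
$(A_{v_l})$ given $\sigma$ is, therefore, the same for all $\sigma$, and it is
enough to bound the average conditional variance. By (\ref{dens}), given $\sigma$,
the vector $(g,Y_{v_1},\ldots,Y_{v_k})$ has density proportional to $e^{-W}$, where
$W$ is the sum of a strictly convex quadratic function and $\sum\rho_lX_l$.

Let $\xi_l$ be equal to $\sigma-M_{v_l}$ on $B$ and to zero elsewhere. For any
direction $\zeta$,
$$
|B|\,\partial_\zeta A_{v_l}=\xi_l\cdot\partial_\zeta M_{v_l}.
$$
This is a mixed second derivative of the convex function $(g,y)\to\Phi(v_l,y)$, so
its square is at most $(\partial^2_\zeta X_l)(\xi_l\cdot\Theta_{v_l}\xi_l)$. By the
Cauchy-Schwarz inequality,
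$$
\Bigl(\partial_\zeta\sum_l\rho_lf_lA_{v_l}\Bigr)^2
\leq\frac{\partial_\zeta^2W}{|B|^2}\sum_l\rho_lf_l^2\,\xi_l\cdot\Theta_{v_l}\xi_l .
$$
Since $\e\,\xi_l\cdot\Theta_{v_l}\xi_l=\e\tr(\Theta^B_{v_l}Q^B_{v_l})$, the lemma
follows from (\ref{BL}) and (\ref{traces}).
\qed

For $0<u\leq1$ let $v(u)=\min\{v:m(v)\geq u\}$ and $p(u)=\Gamma(v(u))$. We will
need two estimates for the overlap. The second one remains useful when $1-p$ is
very small.

\begin{lemma}\label{Lem2}
Suppose that $v_1>0$, that $\Gamma'\leq2/t$ on the support of $\rho$ and that
$|B|\geq n$. Let $0<u_1<u\leq u_2\leq1$ and
$$
\gamma=\frac1{nt}\Bigl(\frac1{u_1(u_2-u_1)}+\frac1{u_1^2}\Bigr).
$$
Then
\begin{align}
\e_{v(u)}(R_B-p(u))^2&\leq C\bigl(p(u_2)-p(u_1)\bigr)+C\gamma,
\label{L2}\\
\e_{v(u)}|R_B-p(u)|&\leq C\sqrt{(1-p(u_1))(p(u_2)-p(u_1))}+C\sqrt\gamma.
\label{L1}
\end{align}
Moreover,
\begin{equation}
\int\e_v(R_B-\Gamma(v))^2\,d\rho(v)\leq C\omega(nt).
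\label{total}
\end{equation}
\end{lemma}
\textbf{Proof.}
Let $\bar A$ be the average of $A_{v(u')}$ over $u'\in(u_1,u_2]$. It has the form
in Lemma \ref{Lem1} with $0\leq f_l\leq(u_2-u_1)^{-1}$, $\sum\rho_lf_l=1$, and
$m_l\geq u_1$ whenever $f_l\neq0$. Hence $\Var\bar A\leq2\gamma$. For $v\leq v'$,
$$
A_{v'}-A_v=\frac1{|B|}\sum_{x\in B}
\Bigl(\sigma_x-\frac{M_{v,x}+M_{v',x}}2\Bigr)(M_{v',x}-M_{v,x}).
$$
The first factor is bounded by $2$ and has second moment at most $1-\Gamma(v)$.
The second factor has second moment $\Gamma(v')-\Gamma(v)$. From now on let
$v=v(u)$. We get
$$
\|A_v-\bar A\|_2^2\leq4\bigl(p(u_2)-p(u_1)\bigr),\qquad
\|A_v-\bar A\|_1^2\leq(1-p(u_1))\bigl(p(u_2)-p(u_1)\bigr).
$$
If $A_v^1,A_v^2$ denote $A_v$ evaluated at the two replicas, then
$$
R_B=A_v^1+A_v^2+\frac1{|B|}\s\,,\qquad
\s=\sum_{x\in B}(\sigma^1_x-M_{v,x})(\sigma^2_x-M_{v,x}).
$$
The last term has mean zero and second moment
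$\e\tr((Q^B_v)^2)/|B|^2\leq2\gamma$, by (\ref{traces}). Since
$\|A_v-\e A_v\|_r\leq2\|A_v-\bar A\|_r+(\Var\bar A)^{1/2}$ for $r=1,2$, this
proves (\ref{L2}) and (\ref{L1}).

The bound (\ref{total}) is trivial for $nt<1$. Otherwise, divide $(0,1]$ into
$j=\lceil\sqrt{nt}\,\rceil$ equal intervals, bound the variance by $1$ on the
first one and use (\ref{L2}) on the others. The increments of $p$ add up to at
most $1$, so the integral does not exceed
$$
\frac Cj+\frac Cj\sum_{1\leq i<j}\frac{j^2}{nt}\Bigl(\frac1i+\frac1{i^2}\Bigr)
\leq C\omega(nt).
$$
\qed

\textbf{Proof of Theorem \ref{Th3}.}
Let $\mu$ be a finitely supported probability measure on $[-\eta/t,\infty)$. For
$0\leq s\leq t$ let $\rho^s$ be the image of $\mu$ under $q\to\eta+sq$, and define
$$
\varphi(s,\mu)=\F\bigl(K+(t-s)U,\rho^s\bigr)+\frac s4\int q^2\,d\mu(q).
$$
Then $\varphi(0,\mu)=\F(K+tU,\eta)$ and $\varphi(t,\mu)=\PP(\rho^t)$. If
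$U=\sum\lambda_Bu_B$ then, by (\ref{dK}) and (\ref{dm}),
\begin{equation}
\partial_s\varphi(s,\mu)
=\frac14\sum_B\lambda_B\int\e_{\eta+sq}(R_B-q)^2\,d\mu(q).
\label{der}
\end{equation}
This is nonnegative, which proves (\ref{upper}).

Now let $j$ be a large integer, and let $f(s)$ be the minimum of $\varphi(s,\mu)$
over measures on the grid $\{0,1/j,\ldots,1\}$. Fix $0<s\leq t$ and a minimizer
$\mu$. By (\ref{dm}), the derivative of $\varphi(s,\cdot)$ at $\mu$ in the direction
$\delta_q-\mu$ equals $\chi(q)-\int\chi\,d\mu$, where
$$
\chi(q)=\frac{sq^2}4-\frac12\int_0^{\eta+sq}\Gamma(v)\,dv .
$$
Thus, every point $q$ in the support of $\mu$ minimizes $\chi$ over the grid. We
have $\chi'=s\psi/2$ with $\psi(q)=q-\Gamma(\eta+sq)$. Comparing $q$ with its
neighbors, we get
$$
\pm\psi(q)+\frac{\psi'(q)}{2j}\geq-O(j^{-2}),
$$
where the implied constant depends only on $N,t,\eta$. At $q=0$ only the plus sign
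is available, but $\psi(0)\leq0$. At $q=1$ only the minus sign is available, but
$\psi(1)\geq0$. In all cases $\psi(q)=O(1/j)$ and $\psi'(q)\geq-O(1/j)$. For large
$j$ this gives, on the support of $\mu$,
$$
\Gamma(\eta+sq)=q+O(1/j)\qquad\mbox{and}\qquad\Gamma'(\eta+sq)\leq2/s .
$$
By (\ref{der}) and (\ref{total}), $\partial_s\varphi(s,\mu)\leq C\omega(ns)+O(j^{-2})$.
The function $f$ is Lipschitz, and its upper right derivative at $s$ is at most
$\partial_s\varphi(s,\mu)$. Since $\int_0^t\omega(ns)\,ds\leq2t\omega(nt)$, for large
$j$ we obtain $f(t)-f(0)\leq Ct\omega(nt)$. The minimizer at $s=t$ then satisfies
(\ref{lower}) and (\ref{contact}).
\qed

\section{Properties of sparse excitations.}\label{SecSparse}

In this section we prove Theorem \ref{Th4} and the lower bound on the mean of
$1-\Gamma$. The key step compares two estimates for the internal energy of the
set on which two replicas differ. Integration by parts makes this energy large,
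while a union bound shows that a small set cannot carry much energy. Let
$$
d_{l,l'}=\bigl|\{x\in B:\sigma^l_x\neq\sigma^{l'}_x\}\bigr| .
$$

\begin{lemma}\label{Lem3}
Let $B$, $n$ and $\kappa$ be as in Theorem \ref{Th4}. For any atom $v$ of $\rho$
and any $r>0$,
$$
m(v)\,\e_v\,I(d_{1,2}\leq r)\bigl(d_{1,2}^2-(d_{1,3}-d_{2,3})^2\bigr)
\leq2r^{3/2}\Bigl(\frac{\log(2n+1)}\kappa\Bigr)^{1/2}.
$$
\end{lemma}
\textbf{Proof.}
Let $D=\{x\in B:\sigma^1_x\neq\sigma^2_x\}$ and
$$
S=I(|D|\leq r)\sum_{\{x,y\}\subseteq D}\frac{g_{xy}\sigma^1_x\sigma^1_y}{\sqrt{K(x-y)}} .
$$
There are at most $(2n+1)^r$ ways to choose a subset of $B$ of size at most $r$
together with signs on it. For each fixed choice, the sum is Gaussian with
variance at most $r^2/2\kappa$. The marginal law of $g$ is standard Gaussian, so the
usual bound on the expected maximum gives
\begin{equation}
\e_vS\leq r^{3/2}\Bigl(\frac{\log(2n+1)}\kappa\Bigr)^{1/2}.
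\label{union}
\end{equation}

Let $v=v_l$. The joint density of two replicas and their fields is the product of
two copies of (\ref{dens}) divided by (\ref{dens0}). The part of its logarithm that
depends on $g$ is
$$
H_K(\sigma^1)+H_K(\sigma^2)-\sum_{i<l}\rho_iX_i-(2\rho_l+m_{l-1})X_l
-\sum_{i>l}\rho_i(X_i^1+X_i^2).
$$
The coefficients of the subtracted terms are positive and add up to $2$. The
derivative of each of these terms in $g_{xy}$ is $\sqrt{K(x-y)}$ times the average of
$\tau_x\tau_y$ under some random probability measure on $\tau\in\Sigma$. For $X_l$
this measure is the conditional law of $\sigma^3$. On $D$ we have
$\sigma^2_x\sigma^2_y=\sigma^1_x\sigma^1_y$. Therefore, integration by parts writes
$\e_vS$ as a combination, with the same coefficients, of the expectations of
$$
I(|D|\leq r)\sum_{\{x,y\}\subseteq D}(1-\sigma^1_x\tau_x\sigma^1_y\tau_y)
=\frac12I(|D|\leq r)\Bigl(|D|^2-\Bigl(\sum_{x\in D}\sigma^1_x\tau_x\Bigr)^2\Bigr)\geq0 .
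$$
We keep only the term coming from $X_l$, whose coefficient is at least $m_l$. Since
$\sum_{x\in D}\sigma^1_x\sigma^3_x=d_{2,3}-d_{1,3}$, comparison with (\ref{union})
finishes the proof.
\qed

\textbf{Proof of Theorem \ref{Th4}.}
Let $T=nt$ and $\delta(u)=1-p(u)$. The function $\delta$ is nonincreasing, so it is
enough to bound $\delta(1/2)$. We may assume that
\begin{equation}
\delta(1/2)\geq C_1\Bigl(\frac{\log(2+T)}T\Bigr)^{1/2}\geq T^{-1/2}
\label{assume}
\end{equation}
for a large absolute constant $C_1$. Fix a small absolute constant $0<\theta<1$ and
divide $(1/4,1/2]$ into $j=\lceil\log(2+T)/\log(1+\theta)\rceil$ equal intervals.
Since $\delta(1/4)/\delta(1/2)\leq\sqrt T$, one of these intervals $(u_1,u_2]$
satisfies $\delta(u_1)\leq(1+\theta)\delta(u_2)$. Let $v=v(u_2)$ and
$\delta=\delta(u_2)$. By (\ref{L1}) and (\ref{assume}),
$$
\e_v|R_B-(1-\delta)|\leq C\sqrt\theta\,\delta+C\sqrt{j/T}\leq\frac\delta{24},
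$$
if we first choose $\theta$ small and then $C_1$ large.

Let $r_0=n\delta/2$ and recall that $d_{1,2}=n(1-R_B)/2$. By Markov's inequality,
each of $d_{1,2},d_{1,3},d_{2,3}$ lies in $[3r_0/4,5r_0/4]$ with probability at
least $5/6$. All three do so with probability at least $1/2$, and then
$$
d_{1,2}^2-(d_{1,3}-d_{2,3})^2\geq r_0^2/4 .
$$
The left hand side is always nonnegative, and $m(v)\geq1/4$. Lemma \ref{Lem3} with
$r=5r_0/4$ now gives $\kappa r_0\leq C\log(2n+1)$. Since $\delta(1/2)\leq\delta$,
this proves (\ref{gap}).
\qed

Next, we turn to the mean of $1-\Gamma$.

\begin{lemma}\label{Lem4}
Let $L\geq2$, $e_1=(1,0,\ldots,0)$ and suppose that $\rho$ is supported in
$[\eta,\eta+t]$. Then
$$
\Bigl(\eta+\sum_{x\neq0}K(x)\Bigr)\int(1-\Gamma)\,d\rho+\int(\eta+t-v)\,d\rho(v)
\geq\frac14\sqrt{K(e_1)}-\log2-\sqrt t .
$$
\end{lemma}
\textbf{Proof.}
Take $\bar v=\eta+t$ and let $\Psi(g,y)=\Phi(\eta,y)+N\bar v/2$. Since $m=0$ on
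$[0,\eta)$, the vector $Y_\eta$ is Gaussian and independent of $g$. By convexity,
\begin{equation}
\e\Psi(g,Y_\eta)-\Psi(0,0)\leq\e\bigl(H_K(\sigma)+Y_\eta\cdot\sigma\bigr).
\label{energy}
\end{equation}
Integration by parts in (\ref{dens}) gives
$\e\,Y_{\eta,x}\sigma_x=\eta\int(1-\Gamma)\,d\rho$. For the couplings we use
(\ref{ibp}) and the inequality $1-qq'\leq(1-q)+(1-q')$ for $q,q'=\pm1$. Together,
they bound the right hand side of (\ref{energy}) by
$$
N\Bigl(\eta+\sum_{x\neq0}K(x)\Bigr)\int(1-\Gamma)\,d\rho .
$$

There are at least $N/3$ disjoint pairs of the form $\{x,x+e_1\}$. By Jensen's
inequality, dropping all fields and all other couplings can only decrease
$\e\Psi(g,Y_\eta)$, so
$$
\e\Psi(g,Y_\eta)\geq\frac N3\sqrt{2K(e_1)/\pi}\geq\frac N4\sqrt{K(e_1)} .
$$
To bound $\Psi(0,0)$, set $g=0$ and start $Y$ from $0$ at time $\eta$. The process
$\Phi(v,Y_v)$ is a submartingale and the drift of each coordinate of $Y$ is at most
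$m(v)$ in absolute value. Hence
$$
\Psi(0,0)\leq\sum_x\e\log2\cosh Y_{\bar v,x}
\leq N\Bigl(\log2+\sqrt t+\int_\eta^{\bar v}m(v)\,dv\Bigr).
$$
The last integral equals $\int(\bar v-v)\,d\rho(v)$.
\qed

\section{Passing from one scale to the next.}\label{SecScales}

We now return to the model (\ref{H}), and set $K=\beta^2w$ and $\eta=\beta^2h^2$.
In this section the constants $c,C>0$, and those implied by $\asymp$, depend only on
$d,\alpha,a,b$. Let $J=\lceil\log_2L\rceil$. For $0\leq j\leq J$ let $B_j$ be a cube
of side $\min(2^j,L)$, so that $B_J=\Lambda$, and let
$$
n_j=|B_j|,\qquad u_j=u_{B_j},\qquad
t_j=\frac a4\,\beta^2\,2^{(j-1)d}\,2^{-2\alpha d(j+1)} .
$$
We also set $u_{J+1}=u_J$. The kernels $u_j$ and $u_{j+1}$ are bounded by
$2^{-(j-1)d}$ and vanish for $|x|>2^{j+1}$. By (\ref{hyp}),
\begin{equation}
t_ju_j\leq K/4\qquad\mbox{and}\qquad t_ju_{j+1}\leq K/4
\qquad\mbox{away from }0 .
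\label{room}
\end{equation}
The sequence $t_j$ is decreasing, and
\begin{equation}
t_j\asymp\beta^2n_j^{1-2\alpha},\qquad T_j:=n_jt_j\asymp\beta^2n_j^{2-2\alpha}.
\label{tj}
\end{equation}
For $|s|\leq t_j$ such that $\eta+q_*s>0$, define
$$
G_j(s)=\F(K-su_j,\eta+q_*s)+\frac{sq_*^2}4-\F(K,\eta).
$$
By (\ref{dK}) and (\ref{dm}),
\begin{equation}
G_j'(0)=\frac14\,\e\bigl\la(R_{B_j}-q_*)^2\bigr\ra ,
\label{Gprime}
\end{equation}
and, in particular, $G_J'(0)=V_L/4$. We will work with the slopes of chords of
$G_j$ rather than with its derivative. First, we find a scale at which the slope is
much larger than the error in Theorem \ref{Th3}.

\begin{lemma}\label{Lem5}
For all large $\beta$ there exists $j_0$, independent of $L$, such that for all
large $L$,
$$
\frac{G_{j_0}(t_{j_0})}{t_{j_0}}\geq c\beta^{-2}
\qquad\mbox{and}\qquad
\omega(T_{j_0})\leq\beta^{-2-c}.
$$
\end{lemma}
\textbf{Proof.}
The assumption $\alpha<3/4$ is equivalent to $(2\alpha-1)^2<1-\alpha$. We can,
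therefore, choose $\lambda_0,\lambda_1>0$ such that
\begin{equation}
\lambda_0(1-\alpha)>1\qquad\mbox{and}\qquad
\lambda_0(2\alpha-1)<\lambda_1<\frac1{2\alpha-1}.
\label{exponents}
\end{equation}
Choose $j_0$ and $i$ such that $2^{j_0d}\asymp\beta^{\lambda_0}$ and
$2^{id}\asymp\beta^{\lambda_1}$, and take $L$ so large that $J>\max(i,j_0)$. By
(\ref{tj}) and (\ref{exponents}), $T_{j_0}\geq\beta^{4+c}$ for large $\beta$, which
proves the second claim.

Write $t=t_{j_0}$, $U=u_{j_0}$ and $K_0=K-2tU$. By (\ref{room}), $K_0\geq K/2$ away
from $0$. Let $\rho$ be given by Theorem \ref{Th3} for the kernel $K_0$, with
$\eta+q_*t$ in place of $\eta$ and with $\eps=\beta^{-2}$. Write
$v=\eta+q_*t+tq$ and let $\mu$ be the law of $q\in[0,1]$ under $\rho$. By
(\ref{lower}),
$$
\F(K-tU,\eta+q_*t)\geq\F(K_0,\rho)+\frac t4\int q^2\,d\mu-Ct\,\omega(T_{j_0}).
$$
On the other hand, (\ref{upper}) with $2t$ in place of $t$ gives
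$$
\F(K,\eta)\leq\F(K_0,\rho)+\frac t8\int(q+q_*)^2\,d\mu .
$$
Subtracting, we obtain
\begin{equation}
\frac{G_{j_0}(t)}t\geq\frac18\int(q-q_*)^2\,d\mu-C\omega(T_{j_0}).
\label{start}
\end{equation}

It remains to bound the variance of $\mu$ from below. Let
$\bar\delta=\int(1-q)\,d\mu$. By Lemma \ref{Lem4}, (\ref{hyp}) and (\ref{contact}),
$$
(b\beta^2+2t)(\bar\delta+\beta^{-2})\geq\frac\beta4\sqrt{a/2}-\log2-\sqrt t .
$$
Since $t=o(\beta^2)$ as $\beta\to\infty$, it follows that $\bar\delta\geq c/\beta$.
Next, apply Theorem \ref{Th4} to $(K_0,\rho)$ with $B=B_i$, $n=n_i$ and
$\kappa=a\beta^2n^{-2\alpha}/2$. By (\ref{exponents}),
$$
\kappa n\asymp\beta^{2-\lambda_1(2\alpha-1)}\geq\beta^{1+c}
\qquad\mbox{and}\qquad
nt\asymp\beta^{2+\lambda_1-\lambda_0(2\alpha-1)}\geq\beta^{2+c},
$$
so the right hand side of (\ref{gap}) is $o(1/\beta)$. Using (\ref{contact}) again,
for large $\beta$ we have $1-q\leq\bar\delta/2$ with $\mu$-probability at least
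$1/2$. The variance of $\mu$ is then at least $\bar\delta^2/8\geq c\beta^{-2}$, and
(\ref{start}) finishes the proof.
\qed

The next lemma allows us to shorten a chord and to move it to the next scale.

\begin{lemma}\label{Lem6}
Let $j\leq J$, $t=t_j$ and $0<\theta\leq1$. Suppose that $s\neq0$,
$|s|\leq\theta t$ and $\eta+q_*s>0$. Then for $i=j$, and also for $i=j+1\leq J$ if
$|s|\leq t_{j+1}$,
$$
\frac{G_i(s)}s\geq\frac{2-\theta}{2-s/t}\cdot\frac{G_j(\theta t)}{\theta t}
-\frac{Ct\,\omega(T_j)}{|s|}.
$$
\end{lemma}
\textbf{Proof.}
Let $K_0=K-t(u_j+u_{j+1})$ and $v_*=\eta+2tq_*$. For $x>0$ define
$$
\psi(x)=\inf_\rho\Bigl(\F(K_0,\rho)+\frac{q_*}2\int(v-v_*)\,d\rho+\frac{tq_*^2}2
+\frac x4\int(v-v_*)^2\,d\rho\Bigr).
$$
This function is nondecreasing and concave. For $|s|\leq t$ and $i\in\{j,j+1\}$ we
can write $K-su_i=K_0+(2t-s)U$ with $U\in\U_{n_j}$. Moreover,
$\eta+q_*s=v_*-(2t-s)q_*$. Expanding the square in (\ref{upper}), we see that
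Theorem \ref{Th3} reads
$$
0\leq\psi\Bigl(\frac1{2t-s}\Bigr)-\F(K-su_i,\eta+q_*s)-\frac{sq_*^2}4
\leq Ct\,\omega(T_j).
$$
Subtracting the same statement for $s=0$, we get
\begin{equation}
|G_i(s)-s\lambda(s)|\leq Ct\,\omega(T_j),\quad\mbox{where}\quad
\lambda(s)=\frac1s\Bigl(\psi\Bigl(\frac1{2t-s}\Bigr)-\psi\Bigl(\frac1{2t}\Bigr)\Bigr).
\label{chord}
\end{equation}
The quantity $2t(2t-s)\lambda(s)$ is the slope of the chord of $\psi$ between
$1/2t$ and $1/(2t-s)$. By concavity it is nonincreasing in $s$, so
$$
\lambda(s)\geq\frac{2-\theta}{2-s/t}\,\lambda(\theta t).
$$
It remains to apply (\ref{chord}) to $G_i(s)$ and to $G_j(\theta t)$.
\qed

\textbf{Proof of Theorem \ref{Th1}.}
Fix a large $\beta$ and let $j_0$ be as in Lemma \ref{Lem5}. For $j_0\leq j\leq J$
let
$$
\theta_j=2^{-d(1-\alpha)(j-j_0)/2},\qquad s_j=\theta_jt_j,\qquad
\Delta_j=\frac{G_j(s_j)}{s_j}.
$$
We have $cs_j\leq s_{j+1}\leq s_j$. For $j<J$, Lemma \ref{Lem6} with $i=j+1$ and
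$s=s_{j+1}$ gives
$$
\Delta_{j+1}\geq\pi_j\Delta_j-\frac{C\omega(T_j)}{\theta_j}
\qquad\mbox{for some}\qquad 1-\frac{\theta_j}2\leq\pi_j\leq1 .
$$
The product of the $\pi_j$ is at least $c$. By (\ref{tj}),
$T_j^{-1/2}\asymp T_{j_0}^{-1/2}\theta_j^2$, so the sum of the errors is at most
$C\omega(T_{j_0})$. By Lemma \ref{Lem5}, for large $\beta$ and $L$,
\begin{equation}
\Delta_J\geq c\Delta_{j_0}-C\omega(T_{j_0})\geq c\beta^{-2}.
\label{top}
\end{equation}

Now let $L\to\infty$ with $\beta$ fixed. Then $t_J$, $\theta_J$ and
$\omega(T_J)/\theta_J$ tend to zero, and we may assume that $t_J\leq\eta/2$. Lemma
\ref{Lem6} with $i=j=J$ and $s=-s_J$ shows that
\begin{equation}
-\frac{G_J(-s_J)}{s_J}\geq(1-\theta_J)\Delta_J-o(1).
\label{left}
\end{equation}
To compare this with the derivative, recall that the free energy is convex in the
standard deviations $\sqrt{K(x)}$ and $\sqrt\eta$. Its derivatives in the
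corresponding variances are nonnegative. They equal at most $1/4$ for each $K(x)$,
$x\neq0$ (counting $x$ and $-x$ separately), and at most $1/2$ for $\eta$. We use the
inequality
$$
2\sqrt x\,(\sqrt{x'}-\sqrt x)\geq x'-x-\frac{(x'-x)^2}x
$$
and the fact that $u_J=1/N$, so that $K(x)\geq4t_J/N$ for $x\neq0$ by (\ref{room}).
Together with (\ref{Gprime}), this yields
$$
G_J(-s_J)\geq-\frac{s_JV_L}4-\frac14\sum_{x\neq0}\frac{s_J^2}{N^2K(x)}-\frac{s_J^2}{2\eta}
\geq-\frac{s_JV_L}4-\theta_Js_J .
$$
By (\ref{left}) and (\ref{top}), $V_L/4\geq c\beta^{-2}-o(1)$.
\qed

It remains to derive Theorem \ref{Th2}.

\textbf{Proof of Theorem \ref{Th2}.}
Let $E(\sigma)=N^{-1}\sum_xg_x\sigma_x$. As in Lemma \ref{Lem1}, the law of
$E(\sigma)$ given $\sigma$ does not depend on $\sigma$. Given $\sigma$, the disorder
$((g_{xy}),(g_x))$ has density proportional to $e^{-W}$ with $\nabla^2W\geq I$. By
(\ref{BL}), $\e\la(E-\e\la E\ra)^2\ra\leq1/N$. Let $f$ be a function of $n$ replicas
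with $|f|\leq1$. Integrating $\e\la f\,(E(\sigma^1)-\e\la E\ra)\ra$ by parts, we get
$$
\Bigl|\e\Bigl\la f\Bigl(q_*+\sum_{2\leq l\leq n}R_{1,l}-nR_{1,n+1}\Bigr)\Bigr\ra\Bigr|
\leq\frac1{\beta h\sqrt N}.
$$
Taking $n=2$, $f=R_{1,2}$ and then $n=3$, $f=R_{2,3}$ gives, up to $O(N^{-1/2})$,
$$
\e\la R_{1,2}R_{1,3}\ra=q_*^2+\frac{V_L}2
\qquad\mbox{and}\qquad
\e\la R_{1,2}R_{3,4}\ra=q_*^2+\frac{V_L}3 .
$$
The first two claims follow. For $B=\Lambda$, the left hand side of (\ref{chi}) equals
$$
\e\la R_{1,2}^2-2R_{1,2}R_{1,3}+R_{1,2}R_{3,4}\ra=\frac{V_L}3+O(N^{-1/2}).
$$
The matrix with entries $\e(\la\sigma_x\sigma_y\ra-\la\sigma_x\ra\la\sigma_y\ra)^2$
is positive semidefinite and translation invariant. The uniform measure on
$\Lambda$ is the average of the translates of the uniform measure on $B$. By
convexity, the left hand side of (\ref{chi}) is smallest when $B=\Lambda$.
\qed

\end{document}
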